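\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\ep{\varepsilon}

\begin{document}

\title{\large\bf The critical exponent in the boundary Harnack principle\\ for non-divergence equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small We prove the boundary Harnack principle for non-divergence elliptic equations in H\"older domains of order $\frac12$, the case left undecided by Bass and Burdzy, and for a range of orders below $\frac12$. If the ellipticity ratio exceeds $n-2$, we find the exact critical order and a sharp integral condition on the boundary.}

\section{Introduction}

The boundary Harnack principle states that two positive solutions which vanish on the same part of the boundary tend to zero at the same rate. It replaces the Hopf--Oleinik lemma in domains which are too rough for the normal derivative to exist. We ask how rough the boundary may be for the equation
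$${\cal L}u\equiv-a_{ij}(x)D_iD_ju=0\eqno({\bf NDE})$$
in dimension $n\ge3$. The matrix $(a_{ij})$ is symmetric and measurable, and for some $\Lambda>1$
\begin{equation}\label{ell}
|\xi|^2\le a_{ij}(x)\xi_i\xi_j\le\Lambda|\xi|^2,\qquad \xi\in\mathbb R^n.
\end{equation}

We consider domains
\begin{equation}\label{dom}
\Omega=\{x:\ x_n>\phi(x')\},\qquad \phi(0)=0,\qquad |\phi(x')-\phi(y')|\le\psi(|x'-y'|).
\end{equation}
Here $\psi$ is continuous, concave and increasing on $[0,\infty[$, $\psi(0)=0$ and $\psi(t)\ge t$. The last requirement is harmless, since $t$ may be added to $\psi$. H\"older domains of order $\alpha$ correspond to $\psi(t)=Ct^\alpha+t$. Put
$${\cal B}_\rho=\{x:\ |x'|<\rho,\ x_n<\psi(2)+\rho\},\qquad A=(0,\psi(2)+\tfrac12).$$
A positive solution $u\in W^2_{n,loc}(\Omega\cap{\cal B}_2)$ of ({\bf NDE}) is called {\it admissible} if it vanishes continuously on $\partial\Omega\cap{\cal B}_2$. The principle asserts that, with one constant $C$ for all admissible $u$ and $v$,
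$$\frac{u(x)}{v(x)}\le C\,\frac{u(A)}{v(A)},\qquad x\in\Omega\cap{\cal B}_1.\eqno({\bf BHP})$$

For harmonic functions in Lipschitz domains ({\bf BHP}) is due to Ancona \cite{An}, Dahlberg \cite{Da} and Wu \cite{Wu}. It was extended to divergence type equations in \cite{CFMS} and to ({\bf NDE}) in \cite{Ba}, \cite{FGMS}. For divergence type equations it remains true in H\"older domains of every order $\alpha>0$, see \cite{BB91}, \cite{BBB}. For the Laplacian even some logarithmic moduli $\psi$ are allowed \cite{Ai}.\medskip

The non-divergence case is different. Bass and Burdzy \cite{BB94} proved ({\bf BHP}) for $\alpha>\frac12$, and for every $\alpha<\frac12$ they constructed a domain and an operator for which it fails. They also showed that all $\alpha>0$ are allowed under an extra uniform regularity assumption on the boundary. Analytic proofs and extensions were given by Kim and Safonov \cite{KS} and by De Silva and Savin \cite{DS20}, \cite{DS22}. For general operators and general H\"older domains these results require $\alpha>\frac12$. To our knowledge, the case $\alpha=\frac12$ has remained open.

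We show that ({\bf BHP}) holds for $\alpha=\frac12$, and that for a given $\Lambda$ the true threshold is smaller than $\frac12$. Set
$$\kappa=(n-2)\Lambda,\qquad p=\frac{2\kappa}{\kappa+1},\qquad \alpha_*=1-\frac1p=\frac12-\frac1{2(n-2)\Lambda}.$$
We prove ({\bf BHP}) under the condition
\begin{equation}\label{Dini}
\int\limits_0^1\Big(\frac{\psi(t)}t\Big)^p\,dt<\infty,
\end{equation}
which in the H\"older scale means $\alpha>\alpha_*$. If $\Lambda>n-2$, then (\ref{Dini}) is also necessary for all moduli $\psi$ of power-like behavior. In particular, ({\bf BHP}) can fail for $\alpha=\alpha_*$. For $n=3$ this covers every $\Lambda>1$.\medskip

Our method comes from Nazarov's proof \cite{N} of the Hopf--Oleinik lemma, which develops the techniques of \cite{LU88} and \cite{S10}. There a solution is compared with $x_n$ in a sequence of thinner and thinner cylinders. Repeated use of a growth lemma makes the influence of the lateral side exponentially small in the aspect ratio, so that the losses form a convergent series. The growth lemma in \cite{N} is ``composite'': one part of the drift is controlled by the Aleksandrov estimate, and the other by an explicit barrier. We split the {\it boundary layer} in this way. Its upper part has small measure and is left to the Aleksandrov estimate. Its lower part is pierced by thin spikes of the complement, and is handled by a barrier built from the distance to a spike. The iteration over layers is also close to the box argument of \cite{BB91}, \cite{BB94}.\medskip

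Section 2 treats the case where the integral (\ref{Dini}) converges. Section 3 contains the counterexample for the case where it diverges.\medskip

We fix the notation. Points are written as $x=(x',x_n)$, $e_n$ is the last coordinate vector, $B_\rho(x)$ is an open ball, and $f_+=\max\{f,0\}$. We write $d(x)={\rm dist}(x,\partial\Omega)$. The function inverse to $\psi$ is denoted by $w$, so that $w(h)\le h$. We put
$$\gamma=\kappa-1>0,\qquad \theta=\frac{\gamma}{\gamma+2}=p-1.$$
By the Fubini theorem, the integral in (\ref{Dini}) equals $\frac p\theta\int_0^{\psi(1)}h^\theta(w(h)^{-\theta}-1)\,dh$. Hence (\ref{Dini}) is equivalent to
\begin{equation}\label{Dini1}
\int\limits_0^1\Big(\frac h{w(h)}\Big)^\theta dh<\infty.
\end{equation}

For a symmetric matrix $X$, the Pucci operators ${\cal P}^+(X)$ and ${\cal P}^-(X)$ are the supremum and the infimum of $a_{ij}X_{ij}$ over all matrices satisfying (\ref{ell}). Inequalities for them are understood in the viscosity sense. A continuous function $U$ with ${\cal P}^+(D^2U)\ge0$ is called a {\it subsolution}. Various positive constants are denoted by $C$, $c$, $\beta$, with or without indices.

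\section{Convergent case}

We need three known facts, see \cite[Theorems 3.2, 4.8 and 4.3]{CC}.\medskip

{\bf Proposition 2.1}. {\it Let $\mu\ge0$ be a constant, and let all functions below be continuous.

{\bf 1} (Aleksandrov estimate). Let ${\cal P}^+(D^2g)\ge-\mu$ in $B_R$, and let $g\le0$ in $B_{2R}\setminus B_R$. Then
$$\sup g_+\le C(n,\Lambda)R\mu\,|\Gamma|^{\frac1n},$$
where $\Gamma\subset B_R$ is the set where $g$ coincides with the concave envelope of $g_+$ in $B_{2R}$.

{\bf 2} (growth lemma). Let $U\ge0$ and ${\cal P}^-(D^2U)\le\mu$ in $B_{4\rho}$. If $U\ge m$ on a subset of $B_\rho$ of measure at least $\eta|B_\rho|$, then
$$U\ge\beta(n,\Lambda,\eta)\,m-C(n,\Lambda)\rho^2\mu\quad\mbox{in}\ \ B_\rho.$$

{\bf 3} (Harnack inequality). If $u\ge0$ and ${\cal P}^-(D^2u)\le0\le{\cal P}^+(D^2u)$ in $B_{2\rho}$, then $\sup_{B_\rho}u\le C(n,\Lambda)\inf_{B_\rho}u$.}\medskip

By the Bony maximum principle \cite{Li}, $W^2_{n,loc}$ solutions of ({\bf NDE}) satisfy both Pucci inequalities in part {\bf 3}. Suppose that such a solution $z$ is continuous up to $\partial\Omega\cap{\cal B}_2$ and nonpositive there. Then $z_+$, extended by zero outside $\Omega$, is a subsolution in ${\cal B}_2$. Indeed, at its zeros any test function touching it from above has a local minimum. We always use this extension.\medskip

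The function $h\mapsto d(x+he_n)$, $h\ge0$, is nondecreasing for $x\in\Omega$. Moreover, (\ref{dom}) and the inequality $w(h)\le h$ give
\begin{equation}\label{dist}
d(x+he_n)\ge w(h/2).
\end{equation}
Put $C_1=(n+16)\Lambda$ and fix $\ep=\ep(n,\Lambda)\in\,]0,\frac14]$ so that
\begin{equation}\label{eps}
(1-2^{-\gamma})\,\ep^{-\gamma-2}>8C_1.
\end{equation}
For $0<r\le1$ we define
$$m_r(h)=\ep\min\Big\{r,\ r^{1-\theta}w\Big(\frac{r+h}2\Big)^\theta\Big\},$$
$$G_r=\{x\in\Omega:\ d(x+he_n)\ge m_r(h)\ \mbox{ for all }h\ge0\}.$$
If $x\in G_r$, then the whole vertical ray above $x$ lies in $G_r$. Every point of $\Omega$ belongs to $G_r$ for all small $r$. The set $\Omega\setminus G_r$ will play the role of the thin cylinder.

We first estimate solutions on $G_r$.\medskip

{\bf Lemma 2.2}. {\it Let (\ref{Dini}) hold, and let $r_k=2^{-k}$. There are numbers $E_k>0$, depending only on $n$, $\Lambda$ and $\psi$, such that $\sum_kr_kE_k<\infty$ and every admissible solution satisfies
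$$e^{-E_k}\le\frac{u(x)}{u(A)}\le e^{E_k},\qquad x\in G_{r_k}\cap{\cal B}_{3/2}.$$}

{\bf Proof}. We claim that for $x\in G_r$ and $h\ge0$
\begin{equation}\label{dist1}
d(x+he_n)\ge\ep r^{1-\theta}w\Big(\frac{r+h}4\Big)^\theta.
\end{equation}
If $w(\frac{r+h}2)\le r$, this follows from the definition of $G_r$. Otherwise $h>r$. Then $d(x+he_n)$ is at least $\ep r$ by the definition, and at least $w(\frac{r+h}4)$ by (\ref{dist}). A weighted geometric mean of these two bounds gives (\ref{dist1}).

Let $x\in G_{r_k}\cap{\cal B}_{3/2}$. If $x_n<A_n$, join $x$ to the level $x_n=A_n$ by a vertical segment. Its length is at most $H=2\psi(2)+\frac12$, and along it the distance to $\partial(\Omega\cap{\cal B}_2)$ is at least $\min\{d,\frac12\}$. The convex set ${\cal B}_{3/2}\cap\{x_n\ge A_n\}$ is at distance at least $\frac12$ from $\partial(\Omega\cap{\cal B}_2)$. So a Harnack chain and (\ref{dist1}) give the required estimate with
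$$E_k=C\Big(1+r_k^{\theta-1}\int\limits_{r_k}^{H+1}\frac{dh}{w(h/4)^\theta}\Big).$$
Since $\sum_{k:\,r_k\le h}r_k^\theta\le Ch^\theta$, we obtain from (\ref{Dini1})
$$\sum_kr_kE_k\le C+C\int\limits_0^{H+1}\Big(\frac h{w(h/4)}\Big)^\theta dh<\infty.\eqno\square$$

The next statement is the composite growth lemma. The layer $\Omega\setminus G_r$ may be much thicker than $r$, but subsolutions decay in it as in a layer of thickness $r$.\medskip

{\bf Lemma 2.3}. {\it There is $C_0=C_0(n,\Lambda)$ with the following property. Let $U\ge0$ be a bounded subsolution in $B_{C_0r}(x^0)$ which vanishes on $G_r$ and outside $\Omega$. Then
$$U(x^0)\le\frac34\sup\limits_{B_{C_0r}(x^0)}U.$$}

{\bf Proof}. Write $C_0r=2R$, where $R\ge r$ will be chosen at the end, and assume $\sup U=1$. Put
$$P(x)=\frac12+\frac{|x-x^0|^2}{2R^2},\qquad g=U-P.$$
Then $g\le0$ outside $B_R(x^0)$, and ${\cal P}^+(D^2g)\ge-n\Lambda R^{-2}$. We may assume that $\sup g>0$.

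Let $y$ belong to the contact set $\Gamma$ of Proposition 2.1. There is an affine function $\ell\ge g_+$ in $B_{2R}(x^0)$ with $\ell(y)=g(y)>0$. Thus $P_1=P+\ell$ satisfies
\begin{equation}\label{touch}
P_1\ge\max\{U,\tfrac12\}\quad\mbox{in}\ \ B_{2R}(x^0),\qquad P_1(y)=U(y).
\end{equation}
In particular, $U(y)>0$, and so $y\in\Omega\setminus G_r$.\medskip

We claim that $y+re_n\in G_r$. Suppose not. Then there are $h\ge0$ and $z\in\partial\Omega$ such that
$$|y+(r+h)e_n-z|<s,\qquad\mbox{where}\quad s=m_r(h)\le\frac r4.$$
Put $t=w(\frac{r+h}2)$ and $\varrho(x)=|x'-z'|$. If $\varrho(x)\le t$, then
$$\phi(x')\ge z_n-\frac{r+h}2>y_n+\frac{r+h}2-s\ge y_n+\frac r4.$$
So the spike $\{\varrho\le t,\ x_n\le y_n+\frac r4\}$ lies outside $\Omega$. As $y\in\Omega$, we have $t<\varrho(y)<s$. In particular $t<r$, and therefore $s=\ep r^{1-\theta}t^\theta$. By the choice of $\theta$, this means that
\begin{equation}\label{balance}
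\Big(\frac ts\Big)^\gamma=\ep^{-\gamma-2}\,\frac{s^2}{r^2}.
\end{equation}

The set $Z=\{t<\varrho<2s,\ |x_n-y_n|<\frac r4\}$ contains $y$, and $\overline Z\subset B_{2R}(x^0)$. In $Z$ we use the barrier
$$\zeta(x)=\frac12\Big[\Big(\frac t\varrho\Big)^\gamma-\Big(\frac t{2s}\Big)^\gamma\Big]-8\,\frac{(x_n-y_n)^2}{r^2}-C_1\frac{4s^2-\varrho^2}{r^2}.$$
Since ${\cal P}^-(D^2\varrho^{-\gamma})=\gamma\varrho^{-\gamma-2}\big(\gamma+1-(n-2)\Lambda\big)=0$, we have
$${\cal P}^+\big(D^2(P_1-\zeta)\big)\le\frac{n\Lambda+16\Lambda-2(n-1)C_1}{r^2}<0\quad\mbox{in}\ \ Z.$$
On the part of $\partial Z$ where $\varrho=t$, we have $U=0$ and $\zeta\le\frac12$. On the rest of $\partial Z$, we have $\zeta\le0$. By (\ref{touch}), $U\le P_1-\zeta$ on $\partial Z$, and hence in $Z$. This forces $\zeta(y)\le0$. However, (\ref{balance}) and (\ref{eps}) give
$$\zeta(y)\ge\frac{s^2}{r^2}\Big(\frac{1-2^{-\gamma}}2\,\ep^{-\gamma-2}-4C_1\Big)>0.$$
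The claim is proved.\medskip

Thus $\Gamma$ does not meet $G_r$, while $\Gamma+re_n\subset G_r$. It follows that each vertical line meets $\Gamma$ in a set of diameter at most $r$, and $|\Gamma|\le CrR^{n-1}$. The Aleksandrov estimate yields
$$U(x^0)-\frac12=g(x^0)\le C(n,\Lambda)\Big(\frac rR\Big)^{\frac1n}.$$
It remains to take $R/r$ large enough.\hfill$\square$\medskip

We can now prove the first main result.\medskip

{\bf Theorem 2.4}. {\it Let the conditions (\ref{ell}), (\ref{dom}) and (\ref{Dini}) be satisfied. Then for all admissible solutions $u$ and $v$ we have in $\Omega\cap{\cal B}_1$
$$u\le Cu(A),\qquad \frac uv\le C\,\frac{u(A)}{v(A)},$$
where $C$ depends only on $n$, $\Lambda$ and $\psi$. In particular, (\,{\bf BHP}) holds in H\"older domains of any order $\alpha>\alpha_*$. This includes $\alpha=\frac12$ for all $n$ and $\Lambda$.}\medskip

{\bf Proof}. Assume $u(A)=v(A)=1$. We choose the lengths of the layers as
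$$\ell_k=C_0r_k\Big\lceil\frac{E_{k+1}+k+1}{\ln(4/3)}\Big\rceil.$$
By Lemma 2.2, there is $k_0$ with $\sum_{k\ge k_0}\ell_k\le\frac14$. Let $U\ge0$ be a bounded subsolution in ${\cal B}_{\rho+\ell_k}$ which vanishes on $G_{r_k}$ and outside $\Omega$. Repeated application of Lemma 2.3 gives
\begin{equation}\label{decay}
\sup\limits_{{\cal B}_\rho}U\le e^{-E_{k+1}-k-1}\sup\limits_{{\cal B}_{\rho+\ell_k}}U.
\end{equation}

First we take the expanding boxes with $\rho_{k_0}=\frac54$ and $\rho_{k+1}=\rho_k+\ell_k\le\frac32$. Put
$$S_k=e^{-E_k}\sup\limits_{\Omega\cap{\cal B}_{\rho_k}}u.$$
This sequence is bounded, because $u$ is continuous on $\overline{\Omega\cap{\cal B}_{3/2}}$. By Lemma 2.2, we can apply (\ref{decay}) to $U=(u-e^{E_k})_+$. We get $S_k\le1+S_{k+1}/e$ for all $k\ge k_0$. Hence $S_{k_0}\le2$, that is,
$$u\le S\equiv2e^{E_{k_0}}\quad\mbox{in}\ \ \Omega\cap{\cal B}_{5/4}.$$

Next we take the shrinking boxes with $\sigma_{k_0}=\frac54$ and $\sigma_{k+1}=\sigma_k-\ell_k\ge1$. Put
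$$M_k=\sup\limits_{G_{r_k}\cap{\cal B}_{\sigma_k}}\frac uv.$$
Lemma 2.2 gives $M_{k_0}\le e^{2E_{k_0}}$. Applying (\ref{decay}) to $U=(u-M_kv)_+\le S$, we obtain
$$u\le M_kv+Se^{-E_{k+1}-k-1}\quad\mbox{in}\ \ \Omega\cap{\cal B}_{\sigma_{k+1}}.$$
On $G_{r_{k+1}}\cap{\cal B}_{3/2}$ we have $v\ge e^{-E_{k+1}}$. Therefore
$$M_{k+1}\le M_k+Se^{-k-1},$$
and all $M_k$ are at most $e^{2E_{k_0}}+S$. Every point of $\Omega\cap{\cal B}_1$ lies in $G_{r_k}$ for large $k$, so the proof is complete.\hfill$\square$\medskip

{\bf Remark 1}. Condition (\ref{Dini}) is preserved under dilations, so the theorem applies in arbitrarily small boxes. A finite covering and the interior Harnack inequality then give the usual global form of the principle in bounded domains which are locally of the form (\ref{dom}).\medskip

We now relate Theorem 2.4 to the earlier results. One can run the same iteration with the plain layer $\{0<x_n-\phi(x')<r\}$, using only its small measure. The Harnack chain from the top of this layer has length of order $\int_r^1dh/w(h/2)$. This leads to (\ref{Dini1}) with $\theta=1$, that is, to the restriction $\alpha>\frac12$ of \cite{BB94}, \cite{KS}, \cite{DS20}. The gain in Lemma 2.3 comes from the geometry of a graph. The chain above a point can be that long only if spikes of the complement pass close to the point, and these spikes absorb the solution.

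On the other hand, \cite{KS} allows twisted H\"older domains and drifts in $L_n$. Theorem 2.4 makes no claim about either.

\section{Divergent case}

In this section we assume that $\Lambda>n-2$ and that the integral (\ref{Dini}) diverges. We also assume that for some $0<\alpha_1\le\alpha_2<1$ and all small $t$
\begin{equation}\label{reg}
\psi(t)t^{-\alpha_1}\ \mbox{ is nondecreasing},\qquad \psi(t)t^{-\alpha_2}\ \mbox{ is nonincreasing}.
\end{equation}

We shall build thin horizontal tubes in a forest of vertical spikes. In the core of a tube the operator hardly feels the spikes, while in the surrounding shell they absorb strongly. The idea of such a forest goes back to the counterexample in \cite{BB94}, and the radial coefficients are those of Gilbarg and Serrin \cite{GS}. To reach the condition (\ref{Dini}), we adjust the density of the forest to $\Lambda$ and let each tube narrow along its length.\medskip

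Let $T\ge5$ and $M\ge1$ be parameters to be chosen later, and put
$$k(\rho)=\frac1M\Big(\frac\rho{w(\rho)}\Big)^\theta.$$
The function $k$ is not summable at zero. By (\ref{reg}), for a.e. small $\rho$
\begin{equation}\label{k}
c\,k(\rho)\le-\rho k'(\rho)\le Ck(\rho),
\end{equation}
where $c$ and $C$ depend only on $\theta$, $\alpha_1$ and $\alpha_2$.\medskip

{\it A tube}. Let $0<b\le\frac12$ and $0<r_0\le\frac b{100T}$. We always take $r_0$ sufficiently small. The symbol $o(1)$ refers to $r_0\to0$ with $T$ and $M$ fixed. Define $r(\xi)$ by
$$\int\limits_{r(\xi)}^{r_0}k(\rho)\,d\rho=\xi,\qquad0\le\xi\le3,$$
and extend it by constants for $\xi<0$ and $\xi>3$. This is the only place where the divergence of the integral is used. Let $\Sigma$ be the segment formed by the points $y(\xi)=(\xi,b,0,\dots,0)$, $0\le\xi\le3$. For $x\in\mathbb R^n$ put
$$r(x)=r(x_1),\qquad K(x)=k(r(x)),\qquad s(x)=\frac{r(x)}{K(x)},\qquad\tau(x)=\frac{{\rm dist}(x,\Sigma)}{r(x)}.$$
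Then $K\ge K_0\equiv k(r_0)$, and $K_0\to\infty$ as $r_0\to0$. From (\ref{k}) we get
\begin{equation}\label{slow}
|Dr|\le\frac1K,\qquad|DK|\le\frac Cr,\qquad
\int\limits_0^\xi\frac{d\xi'}{r(\xi')}=\int\limits_{r(\xi)}^{r_0}\frac{k(\rho)}\rho\,d\rho\le CK(y(\xi)).
\end{equation}
Thus $r$, $K$ and $s$ change by a factor $1+o(1)$ over distances $O(r)$. Over distances $O(s)$, the function $K$ changes by $o(1)$.

The tube is the set ${\cal T}=\{\tau<T+3\}$.\medskip

{\it The spikes}. We identify $z\in\mathbb R^{n-1}$ with $(z,0)$. Let $F\subset\mathbb R^{n-1}\cap{\cal T}$ be a maximal set with $|z-\widetilde z|\ge\max\{s(z),s(\widetilde z)\}$ for distinct $z,\widetilde z\in F$. It is finite. Put $\varrho_z(x)=|x'-z|$. The cylinders $\{\varrho_z<s(z)/2\}$ are disjoint, and for every $x\in{\cal T}$ there is $z\in F$ with $\varrho_z(x)\le2s(x)$. Define
$$\phi_z(x')=4Tr(z)-\psi\big(\max\{|x'-z|,\ w(2Tr(z))\}\big),\qquad t_z=w(6Tr(z)).$$
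The function $\phi_z$ is Lipschitz, has modulus of continuity $\psi$, and equals $2Tr(z)$ near $z$.

Suppose that $x\in{\cal T}$ and $x_n\le\phi_z(x')$. Then
$$\varrho_z\le\psi(\varrho_z)\le4Tr(z)+(T+3)\big(r(z)+\varrho_z/K_0\big).$$
Hence $\varrho_z=O(r(z))$, and then $\psi(\varrho_z)\le6Tr(z)$. So within ${\cal T}$ the spike $\{x_n\le\phi_z(x')\}$ contains a neighborhood of the axis $\{\varrho_z=0\}$ and is contained in $\{\varrho_z\le t_z\}$.

We have $s^{\gamma+2}=M^{\gamma+2}r^2w(r)^\gamma$. Together with (\ref{reg}), this gives
\begin{equation}\label{delta}
\frac{t_z^\gamma}{s(z)^{\gamma+2}}\le\frac\delta{r(z)^2},\qquad\mbox{where}\quad\delta=\frac{(6T)^{\gamma/\alpha_1}}{M^{\gamma+2}}.
\end{equation}
In particular, $t_z=o(s(z))$.\medskip

{\it The domain}. Take the tubes with $b=2^{-j}$, $j\ge1$, each with its own small $r_0$. Set
$$\phi(x')=\max\big\{-(x_2)_+,\ \sup_z\phi_z(x')\big\},$$
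where $z$ runs over the sets $F$ of all tubes. Since $\psi(t)\ge t$ and $r_0\le\frac b{100T}$, the tubes are disjoint. For the same reason, the complement of $\Omega$ inside a tube consists of the spikes of this tube only, and $\phi=0$ for $x_2\le0$. Thus (\ref{dom}) holds.

Near any point with $x_2>0$ the functions $\phi_z$ are uniformly Lipschitz. The complement of $\Omega$ also contains the set $\{x_2\le0,\ x_n\le0\}$. Therefore the bounded domain $D=\Omega\cap{\cal B}_4$ satisfies an exterior cone condition at each boundary point.\medskip

{\it The operator}. Fix a smooth function $0\le\eta\le1$ with $\eta=1$ on $[0,\frac1{10}]$ and $\eta=0$ on $[\frac15,\infty[$. For each tube take smooth functions $0\le\chi_\pm\le1$ with disjoint supports in $\{\tau<T+2\}$, such that
$$\chi_+=1\ \mbox{ on }\ \{\tau\le2\},\qquad\chi_-=1\ \mbox{ on }\ \{3\le\tau\le T+1\}.$$
Let $\Pi_z=D\varrho_z\otimes D\varrho_z$ and $\Pi_z^\perp=I-e_n\otimes e_n-\Pi_z$. Inside the tube we put
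$$(a_{ij})=I+(\Lambda-1)\sum_{z\in F}\eta\Big(\frac{\varrho_z}{s(z)}\Big)\big(\chi_+\Pi_z^\perp+\chi_-\Pi_z\big).$$
Outside the tubes we put $(a_{ij})=I$. These coefficients satisfy (\ref{ell}) and are smooth in $\Omega$. With $\sigma=\frac12(1-\frac{n-2}\Lambda)>0$, we have in the cylinder $\{0<\varrho_z<s(z)/10\}$
\begin{equation}\label{radial}
\begin{array}{ll}
a_{ij}D_iD_j\varrho_z^{-\gamma}=0&\mbox{if}\ \ \tau\le2;\\[3pt]
a_{ij}D_iD_j\varrho_z^{\sigma}=-\Lambda\sigma^2\varrho_z^{\sigma-2}\quad&\mbox{if}\ \ 3\le\tau\le T+1.
\end{array}
\end{equation}

{\it The solution}. Fix a tube. A point $x\in{\cal T}$ is called {\it free} if $\varrho_z(x)\ge s(z)/5$ for all $z\in F$. If $x$ is free and $\tau(x)<7$, then $B_{s(x)/10}(x)\subset\Omega$. Choose free points $x^0\in B_{r_0/8}(y(0))$ and $x^1\in B_{r(3)/8}(y(3))$. Let $B^*$ be the closed ball of radius $s(x^1)/100$ centered at $x^1$. Then $x^0\in\Omega\cap{\cal B}_1$, while $B^*$ lies outside ${\cal B}_2$.

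Let $u$ solve
$${\cal L}u=0\ \mbox{ in }\ D\setminus B^*,\qquad u=1\ \mbox{ on }\ B^*,\qquad u=0\ \mbox{ on }\ \partial D.$$
A classical solution, continuous in $\overline D$, exists by the Perron method with the cone barriers of \cite{Mi}. It is admissible, $0<u\le1$ in $D$, and $a_{ij}D_iD_ju\le0$ in $D$ in the viscosity sense. We extend $u$ by zero outside $\Omega$.

The first lemma shows that positivity travels along the core at a low cost.\medskip

{\bf Lemma 3.1}. {\it There are positive constants $\delta_0$ and $C_*$, independent of $T$ and $M$, with the following property. If $\delta\le\delta_0$ and $r_0$ is small, then for every free point $y$ with $\tau(y)<5$
$$\inf\limits_{B_{s(y)/100}(y)}u\le e^{C_*K(y)}u(x^0).$$}

{\bf Proof}. Let $y(\xi)$ be the point of $\Sigma$ nearest to $y$. Denote by $V(\xi)$ the set of free points in $B_{r(\xi)/8}(y(\xi))$. Join $y$ to any point of $V(\xi)$ by a segment, with detours along the cylinders $\{\varrho_z=s(z)/5\}$. This gives a curve of free points, of length at most $C(n)r(y)$, lying in $\{\tau<7\}$. We apply the growth lemma along this curve, in at most $C(n)K(y)$ steps with $\rho=s(y)/50$. The result is
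\begin{equation}\label{short}
\inf\limits_{V(\xi)}u\ge e^{-C(n,\Lambda)K(y)}\inf\limits_{B_{s(y)/100}(y)}u.
\end{equation}

Now let $\xi\in[0,3]$ be arbitrary, $r=r(\xi)$ and $m=\inf_{V(\xi)}u$. In the ball $B_r(y(\xi))\subset\{\tau<2\}$ we put
$$g=\sum_{z\in F}\Big(\frac{t_z}{\varrho_z}\Big)^\gamma\eta\Big(\frac{\varrho_z}{s(z)}\Big),\qquad U=\min\{u+mg,\ m\}.$$
We have $g\ge1$ on the spikes, so $U=m$ there. By (\ref{radial}) and (\ref{delta}), $a_{ij}D_iD_jg\le C\delta r^{-2}$ off the spikes. Hence
$${\cal P}^-(D^2U)\le C(n,\Lambda)\,\delta mr^{-2}$$
in the whole ball. Further, $U=m$ on $V(\xi)$, and $|V(\xi)|\ge c(n)r^n$ because the cylinders $\{\varrho_z<s(z)/2\}$ are disjoint. The growth lemma with $\rho=r/4$ gives $U\ge(\beta-C\delta)m$ in $B_{r/4}(y(\xi))$. We choose $\delta_0=\beta/(2C)$. Since $g=0$ at free points, we obtain
$$\inf\limits_{V(\xi')}u\ge\frac\beta2\inf\limits_{V(\xi)}u\qquad\mbox{for}\ \ |\xi'-\xi|\le\frac{r(\xi)}{10}.$$
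By (\ref{slow}), at most $CK(y(\xi))$ such steps lead from $\xi$ to $0$. As $x^0\in V(0)$, the statement follows from (\ref{short}).\hfill$\square$\medskip

The second lemma describes the absorption. We keep the assumptions of Lemma 3.1.\medskip

{\bf Lemma 3.2}. {\it There is $\beta_*=\beta_*(n,\Lambda)\in\,]0,1[$ with the following property. Let $\tau(x)\le T$, and let $\mu$ be the supremum of $u$ over $B=B_{12s(x)}(x)$. If $\tau(x)\ge4$, or if $\mu\ge e^{(C_*+1)K(x)}u(x^0)$, then
$$u(x)\le(1-\beta_*)\mu.$$}

{\bf Proof}. Write $s=s(x)$. It suffices to show that $B$ does not meet $B^*$, and that $u\le\mu/2$ on a ball of radius $c(n,\Lambda)s$ contained in $B_{3s}(x)$. The statement then follows from the growth lemma applied to $\mu-u$ with $\rho=3s$.

Let $\tau(x)\ge4$. Then $B\subset\{3\le\tau\le T+1\}$, so $B$ does not meet $B^*$. Take $z\in F$ with $\varrho_z(x)\le2s$. In the cylinder $\{y:\ \varrho_z(y)<s(z)/10,\ |y_n-x_n|<s\}\subset B$ consider the barrier
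$$\zeta(y)=C\Big(\frac{\varrho_z(y)}s\Big)^\sigma+\frac{(y_n-x_n)^2}{s^2}.$$
Take $C=C(n,\Lambda)$ large. Then $\zeta\ge1$ on the boundary of the cylinder, and by (\ref{radial}) we have $a_{ij}D_iD_j\zeta\le0$ off the axis. The axis lies outside $\overline\Omega$, so the maximum principle gives $u\le\mu\zeta$. Finally, $\zeta\le\frac12$ on a ball of radius $cs$ centered at $(z,x_n)$.

Now let $\tau(x)<4$ and $\mu\ge e^{(C_*+1)K(x)}u(x^0)$. If $B$ met $B^*$, then $K(x^1)=K(x)+o(1)$, and Lemma 3.1 with $y=x^1$ would give $\mu>1$. This is impossible. Take a free point $y\in B_s(x)$. By the Harnack inequality and Lemma 3.1,
$$\sup\limits_{B_{s(y)/100}(y)}u\le Ce^{C_*K(y)}u(x^0)\le Ce^{-K_0}\mu\le\frac\mu2.\eqno\square$$

{\bf Theorem 3.3}. {\it Let $\Lambda>n-2$. Let $\psi$ satisfy (\ref{reg}), and let the integral (\ref{Dini}) diverge. Then there are a domain (\ref{dom}) and an operator satisfying (\ref{ell}), with coefficients smooth in $\Omega$, for which both estimates of Theorem 2.4 fail for every constant $C$.}\medskip

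{\bf Proof}. We fix the parameters in the following order. Choose $c_*\in\,]0,\frac14]$ with $(1-\beta_*)e^{13c_*}<1$. Put $T=(C_*+3)/c_*$, and then take $M$ so large that $\delta\le\delta_0$. Finally, take $r_0$ small in each tube.

For a given tube consider the weight
$$W(x)=\max\Big\{\exp\big(K(x)\,(C_*+2-c_*\tau(x))\big),\ e^{-K_0}\Big\}.$$
We have $W=e^{-K_0}$ for $\tau\ge T$, and $W\ge e^{(C_*+1)K}$ for $\tau<4$. Let $\tau(x)\le T$. By (\ref{slow}), in $B_{12s(x)}(x)$ the function $K$ differs from $K(x)$ by $o(1)$, and $\tau$ differs from $\tau(x)$ by at most $(12+o(1))/K(x)$. Therefore
\begin{equation}\label{weight}
W\le e^{13c_*}W(x)\quad\mbox{in}\ \ B_{12s(x)}(x).
\end{equation}

Let $\lambda=\max_{\overline D}\,u/W$. By the maximum principle in $D\cap\{\tau>T\}$, this maximum is attained at a point $x$ with $\tau(x)\le T$. Suppose that $\lambda>u(x^0)$. If $\tau(x)<4$, then
$$u(x)=\lambda W(x)\ge e^{(C_*+1)K(x)}u(x^0).$$
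So Lemma 3.2 applies at $x$ whatever the value of $\tau(x)$ is. Together with (\ref{weight}), it gives
$$\lambda W(x)=u(x)\le(1-\beta_*)e^{13c_*}\lambda W(x)<\lambda W(x).$$
This contradiction shows that $\lambda\le u(x^0)$. Since $\tau(A)>T$, we conclude that
$$u(x^0)\ge e^{K_0}u(A).$$

Along the sequence of tubes $K_0\to\infty$, so the first estimate of Theorem 2.4 fails. Let $v$ be the solution in $D$ with the boundary values $\min\{d,1\}$. It is admissible and $v\le1$. Hence
$$\frac{u(x^0)}{v(x^0)}\ge e^{K_0}v(A)\cdot\frac{u(A)}{v(A)}.$$
The function $v$ does not depend on the tube, so ({\bf BHP}) fails as well.\hfill$\square$\medskip

{\bf Remark 2}. Let $\Lambda>n-2$. Apply Theorem 3.3 with $\psi(t)=t^{\alpha_*}+t$ and combine it with Theorem 2.4. We see that ({\bf BHP}) holds for all operators satisfying (\ref{ell}) and all H\"older domains of order $\alpha$ {\it if and only if}
$$\alpha>\frac12-\frac1{2(n-2)\Lambda}.$$
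For moduli equal to $t^{\alpha_*}\ln^{-q}(1/t)$ near zero, the exact condition is $q>1-\alpha_*$. Letting $\Lambda\to\infty$, we recover the counterexamples of \cite{BB94} for all $\alpha<\frac12$.\medskip

{\bf Remark 3}. For $n\ge4$ and $1<\Lambda\le n-2$ we do not obtain the exact threshold. In this range one can apply Theorem 3.3 in dimension $m=\lceil\Lambda\rceil+1$ and add $n-m$ dummy variables. Together with Theorem 2.4, this places the critical order between
$$\frac12-\frac1{2(\lceil\Lambda\rceil-1)\Lambda}\qquad\mbox{and}\qquad\frac12-\frac1{2(n-2)\Lambda}.$$
In particular, it is always positive and always smaller than $\frac12$.

\end{document}
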